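\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bV}{\mathbf V}
\newcommand{\bv}{\mathbf v}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Ergodicity of the Rayleigh gas]{Ergodicity of the Rayleigh gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equilibrium dynamics of a particle of arbitrary mass in an infinite ideal gas on the line is ergodic and weakly mixing, and that the same holds in every dimension for a non-rotating convex polyhedral body. We also prove that, in a stationary random system of mirrors with arbitrary inclinations, light escapes in almost every direction unless the source is enclosed.
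\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove that the Rayleigh gas, that is, a massive body which collides elastically with an infinite ideal gas in thermal equilibrium, is ergodic for every value of the mass. We use the harmonic analysis developed by G.~Forni and N.~Moll \cite{FM} for geodesic flows on flat surfaces with cone points, and carry it over to an infinite dimensional phase space. The link is that, once every particle is given a second, independent velocity, the phase space of the gas is laminated by flat surfaces. The analysis shows that a conserved function is constant along these surfaces. It then cannot depend on the position of any particle, and ergodicity follows. The same method answers a question on the propagation of light among random mirrors.

\smallskip

Let $K\subset \R^d$, $d\geq 1$, be a compact convex polytope with non-empty interior. It represents a body of mass $m>0$ which translates without rotating. The gas consists of point particles of unit mass which do not interact with each other. A state is given by the velocity $V$ of the body and by a countable set of pairs $(x_i,v_i)$, where $x_i\in\R^d\setminus K$ is the position of a particle relative to the body and $v_i$ is its velocity. Between collisions $\dot x_i=v_i-V$. When a particle of velocity $v$ hits a facet of $K$ with outer unit normal $\mathbf n$, the velocities become
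\begin{equation}
\label{eq:collision}
V'=V+\frac{2}{m+1}\langle v-V,\mathbf n\rangle \mathbf n\,,\qquad
v'=v-\frac{2m}{m+1}\langle v-V,\mathbf n\rangle \mathbf n\,.
\end{equation}
For $d=1$ the body is an interval, and collapsing it gives the classical model of a point mass on the line.

\begin{definition}
Let $\gamma$ be the standard Gaussian measure on $\R^d$ and let $\varrho>0$. The \emph{equilibrium measure} $\nu$ on the space $\Omega$ of states is the law under which $\sqrt m\,V$ has distribution $\gamma$ and the particles form an independent Poisson process of intensity $\varrho\,dx\,\gamma(dv)$ on $(\R^d\setminus K)\times\R^d$.
\end{definition}

The temperature has been set equal to one by a change of the unit of time. Our main theorem reads as follows.

\begin{theorem}
\label{thm:main}
For all $d$, $K$, $m$ and $\varrho$, the motion is defined for all times for $\nu$-almost every state, and gives a measure preserving flow $S_\R$ on $(\Omega,\nu)$. This flow is weakly mixing. In particular, it is ergodic.
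\end{theorem}

By the ergodic theorem and the definition of weak mixing we obtain at once

\begin{corollary}
For $\nu$-almost every state, the time averages of the velocity $V(t)$ of the body are distributed according to the Maxwellian law, and the displacement of the body is $o(t)$. In addition,
$$
\lim_{T\to\infty}\frac1T\int_0^T\big\vert\,\E\langle V(0),V(t)\rangle\big\vert\,dt=0\,.
$$
\end{corollary}

The Rayleigh gas is a basic mechanical model of Brownian motion \cite{Ho,DGL}. For $d=m=1$ collisions only exchange velocities, and the model reduces to the ideal gas \cite{Sp,VS}. For other masses, the difficulty is that the body can catch up with particles it has already met. Strong ergodic properties were proved when the body is confined: to an interval by S.~Goldstein, J.~Lebowitz and K.~Ravishankar \cite{GLR}, to a half-line under a constant force by C.~Boldrighini, A.~Pellegrinotti, E.~Presutti, Ya.~Sinai and M.~Soloveichik \cite{BPPSS}, and by a semipermeable barrier in higher dimension by L.~Erd\H os and D.~Tuyen \cite{ET}. For the free body on the line, diffusive bounds on the displacement were obtained in \cite{SS,ST} (see also \cite{BTT}). To the best of our knowledge, the ergodicity of this system has remained open for every $m\neq1$.

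\medskip

The doubled gas carries three flows. The flow $\phi^X_\R$ moves all particles with their first velocities, the flow $\phi^Y_\R$ moves them with their second velocities, and the circle action $\phi^\Theta_\R$ rotates the two velocities of each particle into each other. Their generators obey the same relations as on the unit tangent bundle of a flat surface:
$$
[X,Y]=0\,,\quad [\Theta,X]=Y\,,\quad[\Theta,Y]=-X\,.
$$
The role of cone points is played by multiple collisions and by collisions with edges of $K$. Although there are infinitely many particles, these events have finite density, since they all take place at the body. We call such a structure a \emph{flat lamination} (see Definition~\ref{def:lam}).

\begin{theorem}
\label{thm:parallel}
On a flat lamination, every bounded measurable function invariant under $\phi^X_\R$ is invariant under $\phi^Y_\R$.
\end{theorem}

For functions of Sobolev class on the unit tangent bundle of a flat surface, this is proved in \cite[Corollary 4.2]{FM} by means of Cauchy--Riemann operators, in the spirit of \cite{GK,Fo}. The regularity assumption was removed, for the double of a triangle, in the preprint \cite{OAI}, which proves the ergodicity of irrational triangular billiards. Our proof of Theorem~\ref{thm:parallel} follows these two works: the identities are those of \cite{FM}, and the double approximation in section~\ref{sec:invariant} is that of \cite{OAI}. We give it in full since our phase space is not a manifold. What is new here is the flat lamination attached to the gas, and the deduction of ergodicity from it.

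\medskip

Theorem~\ref{thm:parallel} also applies to a particle which moves among fixed obstacles.

\begin{definition}
A \emph{stationary mirror system} is a random, locally finite family of closed segments in $\R^2$, reflecting on both sides, whose law is translation invariant and which has finitely many corners per unit area on average. A \emph{corner} is a point of the union of the mirrors near which this union is not a single open segment. The \emph{vacant component} is the connected component of the origin in the complement of the mirrors.
\end{definition}

\begin{theorem}
\label{thm:mirrors}
For a stationary mirror system the following holds almost surely. If the vacant component is unbounded, then the light ray issued from the origin is unbounded for almost every initial direction.
\end{theorem}

In the Poisson mirror model, segments of length $\ell$ are centered at the points of a Poisson process of unit intensity, with independent and identically distributed inclinations. M.~Harris \cite{Ha} proved that light can escape at low density, under a rationality assumption on the inclinations. The general case, and in particular that of uniform inclinations, appears among the problems of G.~Grimmett \cite{Gr}. For small $\ell$ the vacant component is unbounded with positive probability, since this is already so when the mirrors are replaced by discs of diameter $\ell$ (see \cite{MR}). Hence we have

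\begin{corollary}
In the Poisson mirror model, for any law of the inclinations, the probability that light escapes equals the probability that the vacant component is unbounded. It is positive for all small $\ell$.
\end{corollary}

We do not address mixing or the invariance principle for the body. The method does not cover curved bodies, nor a gas with a positive density of heavy particles.

\section{Structure of the Paper}

The proof of Theorem~\ref{thm:main} has an analytic part and a mechanical part. The analytic part rests on a telescoping identity for Fourier coefficients (Lemma~\ref{lemma:telescope}) and on the a priori bound derived from it (Lemma~\ref{lemma:apriori}). The mechanical part rests on an estimate of the frequency of multiple collisions (Lemma~\ref{lemma:corners}).

\smallskip

Section~\ref{sec:GA} introduces flat laminations, their horizontal Sobolev space and their Cauchy--Riemann operators. Section~\ref{sec:invariant} contains the proof of Theorem~\ref{thm:parallel}. In section~\ref{sec:gas} we turn to the Rayleigh gas: we construct its lamination in subsection~\ref{ssec:doubled} and prove Theorem~\ref{thm:main} in subsection~\ref{ssec:ergodicity}. Theorem~\ref{thm:mirrors} is proved in section~\ref{sec:mirrors}.

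\section{Geometry and Analysis on Flat Laminations}
\label{sec:GA}

We identify $\R^2$ with $\C$. Norms and inner products are those of $L^2(M,\mu)$, linear in the first variable. The letter $C$ denotes constants which depend only on the lamination.

\subsection{Local homogeneous structure}

\begin{definition}
\label{def:lam}
A \emph{flat lamination} is a standard probability space $(M,\mu)$ together with a Borel function $r:M\to(0,1]$, a Borel family of maps $T_z:\{r>|z|\}\to M$, $z\in\C$, and a measure preserving Borel circle action $\phi^\Theta_\R$, such that:
\begin{enumerate}
\item[(L1)] $T_0$ is the identity, $|r(T_z\omega)-r(\omega)|\leq|z|$, and $T_{z'}T_z\omega=T_{z+z'}\omega$ whenever $|z|+|z'|<r(\omega)$;
\item[(L2)] each $T_z$ is injective and preserves the measure of subsets of its domain;
\item[(L3)] $r\circ\phi^\Theta_\theta=r$ and $T_z\circ\phi^\Theta_\theta=\phi^\Theta_\theta\circ T_{e^{i\theta}z}$;
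\item[(L4)] $\mu\{r<\epsilon\}\leq C\epsilon^2$ for all $\epsilon>0$.
\end{enumerate}
\end{definition}

The function $r$ plays the role of the distance to the cone points. The product of two flat laminations is again one, with the diagonal actions and the minimum of the two functions $r$.

Composing small translations in the real direction, and in the imaginary direction, we obtain local flows $\phi^X_t$ and $\phi^Y_t$.

\begin{lemma}
\label{lemma:clearance}
Let $0<\epsilon<1/2$ and $T\geq0$. Outside a set of measure at most $C(T\epsilon+\epsilon^2)$, the orbit $\phi^X_t\omega$ is defined and stays in $\{r\geq\epsilon\}$ for $|t|\leq T$. The same holds for $\phi^Y_t$. In particular, both flows are almost everywhere defined for all times, and they preserve $\mu$.
\end{lemma}

\begin{proof}
Follow the orbit, forward and backward, in steps of length $\epsilon$. If a step starts in $\{r\geq2\epsilon\}$, then it is defined and stays in $\{r\geq\epsilon\}$. By (L2), the set of points which first reach $\{r<2\epsilon\}$ after a given number of steps has measure at most $\mu\{r<2\epsilon\}$. There are at most $2T/\epsilon+3$ cases, so the bound follows from (L4). The last assertion follows by letting $\epsilon\to0$, and from (L2).
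\end{proof}

\subsection{A Fourier decomposition}

For $n\in\Z$ and $u\in L^2(M,\mu)$ we set
$$
u_n=\pi_nu=\frac1{2\pi}\int_0^{2\pi}e^{-in\theta}\,u\circ\phi^\Theta_\theta\,d\theta\,.
$$
The $\pi_n$ are mutually orthogonal projections whose sum is the identity. We will also use the tail projections
$$
P_N=\sum_{k\geq0}\pi_{N+1+2k}\,,\qquad N\in\Z\,.
$$
By (L3), all these projections commute with multiplication by bounded functions of $r$.

\subsection{Sobolev spaces}

Let $\mathcal D$ be the algebra of Borel functions $u$ which vanish on $\{r<\epsilon\}$ for some $\epsilon>0$, such that $z\mapsto u(T_z\omega)$ is smooth for every $\omega$, and such that its derivatives of any given order $\geq0$ at $z=0$ are bounded on $M$. Let $Xu$ and $Yu$ be the derivatives at $z=0$ with respect to $\operatorname{Re}z$ and $\operatorname{Im}z$, and let $\nabla u=(Xu,Yu)$. The operators $X$ and $Y$ commute on $\mathcal D$. They are skew-symmetric by Lemma~\ref{lemma:clearance}.

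Fix a smooth probability density $\chi$ with compact support in the open unit disc. If $u$ is a bounded Borel function which vanishes on $\{r\leq3\epsilon\}$, we define
$$
J_\epsilon u(\omega)=\int_\C u(T_z\omega)\,\epsilon^{-2}\chi(z/\epsilon)\,dz\quad\text{if }r(\omega)>\epsilon\,,
$$
and $J_\epsilon u(\omega)=0$ otherwise. This function vanishes on $\{r\leq2\epsilon\}$, and by (L1) it is an ordinary convolution in each chart $z\mapsto T_z\omega$. Hence $J_\epsilon u\in\mathcal D$, and
\begin{equation}
\label{eq:smoothing}
\|J_\epsilon u\|\leq\|u\|\,,\quad \sup|J_\epsilon u|\leq\sup|u|\,,\quad\sup|\nabla J_\epsilon u|\leq C\epsilon^{-1}\sup|u|\,.
\end{equation}
For any bounded Borel function $f$ we write
$$
f^\epsilon=J_\epsilon\big(\mathbf 1_{\{r>3\epsilon\}}f\big)\,.
$$
On $\{r>|a|+|b|\}$ we have $T_{a+ib}=\phi^X_a\phi^Y_b$, and measure preserving Borel flows act strongly continuously on $L^2$. It follows that $f^\epsilon\to f$ in $L^2$. In particular, $\mathcal D$ is dense in $L^2$ and $\nabla$ is closable.

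We let $H^{1,0}(M)\subset L^2(M,\mu)$ be the completion of $\mathcal D$ for the norm $(\|u\|^2+\|\nabla u\|^2)^{1/2}$. A bounded sequence in $H^{1,0}(M)$ which converges weakly in $L^2$ converges weakly in $H^{1,0}(M)$. For $u\in H^{1,0}(M)$ we have, by density,
\begin{equation}
\label{eq:flow}
\|u\circ\phi^X_t-u\|\leq|t|\,\|Xu\|\,,\qquad\|u\circ\phi^Y_t-u\|\leq|t|\,\|Yu\|\,.
\end{equation}

\subsection{Creation and annihilation}

The Cauchy--Riemann operators are $\partial^\pm=X\pm iY$. The next lemma is the analogue of the basic identities of \cite[\S3]{FM}.

\begin{lemma}
\label{lemma:CR}
The projections $\pi_n$ preserve $\mathcal D$ and $H^{1,0}(M)$. For all $u,w\in H^{1,0}(M)$ and all $n\in\Z$,
$$
\pi_n\partial^\pm u=\partial^\pm u_{n\pm1}\,,\qquad
\langle\partial^+u,\partial^+w\rangle=\langle\partial^-u,\partial^-w\rangle=\langle\nabla u,\nabla w\rangle\,.
$$
\end{lemma}

\begin{proof}
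By density we may take $u,w\in\mathcal D$. Property (L3) shows that $\pi_n$ preserves $\mathcal D$ and that
$$
(\partial^\pm u)\circ\phi^\Theta_\theta=e^{\mp i\theta}\,\partial^\pm(u\circ\phi^\Theta_\theta)\,.
$$
Integration against $e^{-in\theta}$ gives the first identity. Since $X$ and $Y$ commute and are skew-symmetric, $\langle Yu,Xw\rangle=\langle Xu,Yw\rangle$. The cross terms in $\langle\partial^\pm u,\partial^\pm w\rangle$ therefore cancel, which gives the second identity. Together they show that $\pi_n$ is bounded for the Sobolev norm.
\end{proof}

Whenever $u_n,w_n\in H^{1,0}(M)$ we set
$$
B_n(u,w)=\langle\nabla u_n,\nabla w_n\rangle\,.
$$

\begin{lemma}
\label{lemma:telescope}
For all $u,w\in\mathcal D$ and all $N\in\Z$,
$$
B_N(u,w)=2i\big(\langle P_NXu,Yw\rangle-\langle P_NYu,Xw\rangle\big)\,.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:CR},
$$
\begin{aligned}
B_{n+1}(u,w)-B_{n-1}(u,w)&=\langle\pi_n\partial^+u,\partial^+w\rangle-\langle\pi_n\partial^-u,\partial^-w\rangle\\
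&=2i\big(\langle\pi_nYu,Xw\rangle-\langle\pi_nXu,Yw\rangle\big)\,.
\end{aligned}
$$
We sum over $n=N+1,N+3,\dots$, and note that $B_n(u,w)\to0$ because $\partial^+u$ and $\partial^+w$ are square integrable.
\end{proof}

\section{Invariant functions}
\label{sec:invariant}

In this section an \emph{invariant function} is a real function $f$, with $|f|\leq1$, which is invariant under $\phi^X_\R$. We always choose a Borel version which is constant on every orbit. For instance, we can take the upper limit of the time averages on complete orbits, and zero on the other orbits.

\subsection{A priori bounds}

\begin{lemma}
\label{lemma:apriori}
Let $f$ be an invariant function. For every $n\in\Z$ we have $f_n\in H^{1,0}(M)$ and $\|\nabla f_n\|\leq C$, and $(f^\epsilon)_n\to f_n$ weakly in $H^{1,0}(M)$. If $g$ is another invariant function, then
$$
B_{n+1}(f,g)=B_{n-1}(f,g)\,.
$$
\end{lemma}

\begin{proof}
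Since $f$ is constant on orbits, $Xf^\epsilon$ vanishes outside $A=\{r\leq4\epsilon\}$. By \eqref{eq:smoothing} and (L4),
$$
\|Xf^\epsilon\|\leq C\,,\qquad\|\mathbf 1_AYf^\epsilon\|\leq C\,.
$$
The projection $P_n$ commutes with $\mathbf 1_A$, so Lemma~\ref{lemma:telescope} gives
$$
B_n(f^\epsilon,f^\epsilon)\leq4\,\|Xf^\epsilon\|\,\|\mathbf 1_AYf^\epsilon\|\leq C\,.
$$
As $f^\epsilon\to f$ in $L^2$, the first assertions follow.

The functions $Xf^\epsilon$ are bounded in $L^2$ and are supported on sets whose measure tends to zero. Hence they converge weakly to zero. Passing to the limit in
$$
2\pi_nXf^\epsilon=\partial^+(f^\epsilon)_{n+1}+\partial^-(f^\epsilon)_{n-1}
$$
we find that $\partial^+f_{n+1}=-\partial^-f_{n-1}$. The same holds for $g$, and by Lemma~\ref{lemma:CR}
$$
B_{n+1}(f,g)=\langle\partial^+f_{n+1},\partial^+g_{n+1}\rangle=\langle\partial^-f_{n-1},\partial^-g_{n-1}\rangle=B_{n-1}(f,g)\,.\qedhere
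$$
\end{proof}

\subsection{Horizontal invariance}

\begin{lemma}
\label{lemma:approx}
Let $f$ be an invariant function and let $0<\eta<1$. There exists an invariant function $g$ such that $\|g-f\|\leq C\sqrt\eta$ and $B_N(f,g)=0$ for all $N\in\Z$.
\end{lemma}

\begin{proof}
For small $\epsilon>0$ let
$$
\tau(\omega)=\inf\{|t|:\ r(\phi^X_t\omega)<6\epsilon\}\,,\qquad\psi=\min(1,\epsilon\tau/\eta)\,.
$$
The function $\psi$ vanishes on $\{r<6\epsilon\}$ and is $(\epsilon/\eta)$-Lipschitz along orbits. By Lemma~\ref{lemma:clearance} we have $\mu\{\psi<1\}\leq C\eta$ as soon as $\epsilon^2\leq\eta$.

Let $w^\epsilon=J_\epsilon(\psi f)$. This function vanishes on $\{r<5\epsilon\}$, and $|w^\epsilon|\leq1$. In each chart it is the convolution of a function which is $(\epsilon/\eta)$-Lipschitz in the real direction. Together with \eqref{eq:smoothing}, this gives
\begin{equation}
\label{eq:w}
|Xw^\epsilon|\leq\frac\epsilon\eta\,,\quad|\nabla Xw^\epsilon|\leq\frac C\eta\,,\quad|\nabla w^\epsilon|\leq\frac C\epsilon\,,\quad\|w^\epsilon-f^\epsilon\|\leq C\sqrt\eta\,.
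\end{equation}
Let $g$ be a weak limit of $w^\epsilon$ along a sequence $\epsilon\to0$. Then $|g|\leq1$ and $\|g-f\|\leq C\sqrt\eta$. By \eqref{eq:flow} and \eqref{eq:w}, the function $g$ is invariant. By Lemma~\ref{lemma:telescope} we have $B_N(w^\epsilon,w^\epsilon)\leq C/\eta$, so that $(w^\epsilon)_N\to g_N$ weakly in $H^{1,0}(M)$ along the same sequence.

Now let $\delta\leq\epsilon$. The function $P_NXf^\delta$ is supported in $\{r\leq4\delta\}$, where $Yw^\epsilon$ vanishes. Lemma~\ref{lemma:telescope} then reduces to
$$
B_N(f^\delta,w^\epsilon)=-\langle P_N(\partial^+-\partial^-)f^\delta,Xw^\epsilon\rangle\,.
$$
By Lemma~\ref{lemma:CR} and integration by parts,
$$
\langle P_N\partial^\pm f^\delta,Xw^\epsilon\rangle=-\langle P_{N\pm1}f^\delta,\partial^\mp Xw^\epsilon\rangle\,.
$$
We apply \eqref{eq:w}, and let first $\delta\to0$ and then $\epsilon\to0$. The result is
$$
|B_N(f,g)|\leq\frac C\eta\big(\|P_{N+1}f\|+\|P_{N-1}f\|\big)\,.
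$$
The right hand side tends to zero as $N\to+\infty$. By Lemma~\ref{lemma:apriori}, the left hand side depends only on the parity of $N$. Hence it vanishes for every $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parallel}]
It is enough to consider an invariant function $f$ in the above sense. Let $g^\eta$ be given by Lemma~\ref{lemma:approx}. Then $g^\eta\to f$ in $L^2$ as $\eta\to0$. By Lemma~\ref{lemma:apriori}, the coefficients $(g^\eta)_N$ are bounded in $H^{1,0}(M)$ uniformly in $\eta$, so they converge weakly to $f_N$ in that space. Therefore
$$
\|\nabla f_N\|^2=\lim_{\eta\to0}B_N(f,g^\eta)=0\,.
$$
By \eqref{eq:flow} every $f_N$ is invariant under $\phi^Y_\R$, and so is $f$.
\end{proof}

\section{The Rayleigh gas}
\label{sec:gas}

We will make repeated use of the Mecke formula \cite[Chapter 4]{LP}. For a Poisson process $\xi$ with intensity measure $\Lambda$ and a measurable function $G\geq0$, it states that
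$$
\E\sum_{p\in\xi}G(\xi,p)=\int\E\,G(\xi+p,p)\,\Lambda(dp)\,,
$$
where $\xi+p$ is the configuration with the point $p$ added. The same formula holds for sums over $k$-tuples of distinct points. In particular, an almost sure property of $\xi$ holds for $\xi+p$, for almost all $(\xi,p)$.

\subsection{The doubled gas}
\label{ssec:doubled}

In a \emph{doubled state}, the velocities are replaced by linear maps $\bV,\bv_i:\R^2\to\R^d$, that is, by matrices with two columns. The measure $\mu$ is defined like $\nu$, with the two columns of each matrix independent and equally distributed. The rule \eqref{eq:collision} is linear, so we can apply it to both columns at once. It is then an involution which reflects $\bv-\bV$ in the hyperplane $\mathbf n^\perp$. In the operator norm it satisfies
\begin{equation}
\label{eq:speed}
|\bV'|\leq3(|\bv|+|\bV|)\,.
\end{equation}

Let $M$ be the set of doubled states, with positions outside the interior of $K$, such that:
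\begin{enumerate}
\item[(a)] for every $R>0$, only finitely many particles satisfy the inequality $\dist(x_i,K)\leq R(1+|\bv_i|)$;
\item[(b)] at most one particle touches $K$; if $x_i$ does, then it lies in the relative interior of a facet, with normal $\mathbf n$, and the linear form $l(z)=\langle(\bv_i-\bV)z,\mathbf n\rangle$ is not zero.
\end{enumerate}
A state with a touching particle is identified with its image under the collision rule, which changes $l$ into $-l$. The set $M$ has full measure. The circle acts on it by composing all the matrices on the right with the rotation of angle $\theta$. This action preserves $\mu$, because the velocities are Gaussian.

For $\omega\in M$ and small $z\in\R^2$, we define $T_z\omega$ by keeping the matrices fixed and moving the particles according to
$$
x_j\longmapsto x_j+(\bv_j-\bV)z\,.
$$
If a particle touches $K$, we use the representative of $\omega$ for which $l(z)\geq0$. When $l(z)=0$ the collision rule changes neither $\bV z$ nor $\bv_iz$, so the two representatives give the same result. By (a), no other particle reaches $K$ for small $z$.

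In this way every state has a chart $z\mapsto T_z\omega$. The charts are compatible, in the sense that $T_{z'}T_z\omega=T_{z+z'}\omega$ for $z$ in the chart and $z'$ small enough. They therefore partition $M$ into translation surfaces, in general incomplete, on which collisions occur along straight lines. We let $r(\omega)$ be the largest radius, at most $1$, of an open disc to which the chart of $\omega$ extends as a local isometry, and we keep the notation $T_z\omega$ for the extension. A compact subset of this disc meets only finitely many collision lines, so $r$ and $T_z$ are Borel. Properties (L1) and (L3) hold by construction.

The map $T_z$ is the time-one map of the gas with velocities $\bV z$, $\bv_iz$, in which each collision is applied to the whole matrices.

\begin{lemma}
\label{lemma:Liouville}
The doubled gas satisfies {\rm(L2)}.
\end{lemma}

\begin{proof}
The map $T_z$ is injective because the motion can be reversed. By (L3) we may assume that $z$ is real, so that the motion is driven by the first columns. It suffices to consider a set $A\subset\{r>|z|\}$ on which exactly $k$ particles take part in collisions.

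Let $\mathbb P$ be the law of the doubled Poisson gas in the whole of $\R^d$. The law of the particles under $\mu$ is $\mathbb P$ conditioned on $K$ being empty. Let $\lambda_k$ be the product of Lebesgue and Gaussian measures on the states of the body and of $k$ labelled particles. By the Mecke formula,
$$
\mu(A)=c_k\,(\lambda_k\otimes\mathbb P)(\widetilde A)\,.
$$
Here $c_k$ is a constant, and $\widetilde A$ is the set of all ways of splitting a state of $A$ into the body with its $k$ colliding particles, labelled in any order, and the remaining gas. The same formula holds for $T_zA$, with the particles which collide in the reversed motion.

On $\widetilde A$ the motion is a skew product. On the first factor it is the motion of a finite system with elastic collisions. This preserves $\lambda_k$: for the positions and the first columns we use Liouville's theorem and the conservation of energy, while the second columns undergo linear maps which preserve their kinetic energy. On the second factor it is the shear $(x,\bv)\mapsto(x+\bv z-q,\bv)$, where the displacement $q$ of the body depends only on the first factor. This shear preserves $\mathbb P$. Hence $\mu(T_zA)=\mu(A)$.
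\end{proof}

\begin{lemma}
\label{lemma:corners}
The doubled gas satisfies {\rm(L4)}.
\end{lemma}

\begin{proof}
For $s>0$, let $Z_s$ be the set of points $x$ such that the closed ball $B(x,s)$ meets two facets of $K$. For small $s$ it lies in the $Cs$-neighborhood of the faces of codimension two, and it is empty if $d=1$. Hence, for all $s>0$,
$$
\operatorname{vol}Z_s\leq Cs^2(1+s)^d\,,\qquad\operatorname{vol}\{0<\dist(\cdot,K)\leq s\}\leq Cs(1+s)^d\,.
$$
Let $\epsilon\leq1$ and $a_i=|\bv_i|+|\bV|$. Consider the following two events:
\begin{itemize}
\item some particle satisfies $x_i\in Z_{\epsilon a_i}$;
\item two distinct particles satisfy
$$
\dist(x_i,K)\leq\epsilon a_i\quad\text{and}\quad\dist(x_j,K)\leq\epsilon(|\bv_j|+3a_i)\,.
$$
\end{itemize}
By the Mecke formula and the finiteness of Gaussian moments, each event has probability at most $C\epsilon^2$. We claim that $r\geq\epsilon$ if neither occurs and no particle touches $K$.

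If $\dist(x_i,K)>\epsilon a_i$ for all $i$, then there is no collision for $|z|<\epsilon$, and the claim is clear. Otherwise, let $\dist(x_i,K)\leq\epsilon a_i$. The ball $B(x_i,\epsilon a_i)$ meets a single facet, so inside this ball $K$ coincides with a half-space. For the system formed by the body and this particle, the disc $|z|<\epsilon$ thus contains at most one collision line. Beyond that line the relative position of the particle is the mirror image of $x_i+(\bv_i-\bV)z$, which still lies in the ball and outside $K$. By \eqref{eq:speed} the body moves by at most $3\epsilon a_i$. Since the second event does not occur, no other particle reaches it. The chart therefore extends to the whole disc.
\end{proof}

We have shown that $M$ is a flat lamination. Under $\phi^X_\R$, the positions and the first columns follow the dynamics of the Rayleigh gas. By Lemma~\ref{lemma:clearance}, this dynamics is almost surely defined for all times, with finitely many collisions in any bounded time interval, and it preserves $\nu$. This proves the first part of Theorem~\ref{thm:main}.

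\subsection{Ergodicity}
\label{ssec:ergodicity}

A flow is weakly mixing if its product with itself is ergodic. We therefore consider two independent gases, and a bounded Borel function $F$ on $\Omega\times\Omega$ which is invariant under $S_t\times S_t$.

We regard $F$ as a function on the flat lamination $M\times M$ which does not depend on the second columns. It is invariant under $\phi^X_\R$. By Theorem~\ref{thm:parallel}, it is invariant under $\phi^Y_\R$.

For $\zeta\in\Omega\times\Omega$, we write $\zeta+(x,v)$ for the state obtained by adding a particle to the first gas. The two lemmas below apply equally to the second gas.

\begin{lemma}
\label{lemma:move}
For almost all $(\zeta,v)$, the function $x\mapsto F(\zeta+(x,v))$ is almost everywhere constant on each connected component of $\R^d\setminus K$.
\end{lemma}

\begin{proof}
Let $\omega\in M\times M$ be a doubled state over $\zeta$, and let $w$ denote the second velocity of the added particle. By the Mecke formula, for almost all $(\omega,v)$ and all rational $s>0$,
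\begin{equation}
\label{eq:added}
F(\zeta+(x,v))=F\big(\phi^Y_s(\omega+(x,v,w))\big)\quad\text{for almost all }(x,w)\,.
\end{equation}
Fix such a pair $(\omega,v)$. Let $q(t)$ be the displacement of the first body along the orbit $\phi^Y_t\omega$. If $x+tw-q(t)\notin K$ for $0\leq t\leq s$, then the added particle does not affect the motion. In that case, since $F$ ignores second velocities, the right hand side of \eqref{eq:added} equals
$$
h_s\big(x+sw-q(s)\big)\,,\qquad\text{where }h_s(y)=F\big(\phi^Y_s\omega+(y,v)\big)\,.
$$

Let $x_0\notin K$ and $a=\dist(x_0,K)/6$. Choose a rational $s>0$ such that $|q(t)|\leq a$ for $0\leq t\leq s$. Given $x,y\in B(x_0,a)$, let
$$
w=\frac{y-x+q(s)}{s}\,.
$$
Then $|sw|\leq3a$, so $x+tw-q(t)$ stays within distance $5a$ of $x_0$ and avoids $K$. The change of variables $(x,w)\mapsto(x,y)$ preserves null sets. Hence
$$
F(\zeta+(x,v))=h_s(y)\quad\text{for almost all }x,y\in B(x_0,a)\,.
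$$
The left hand side is therefore almost everywhere constant near $x_0$, and the statement follows.
\end{proof}

\begin{lemma}
\label{lemma:remove}
For almost all $(\zeta,x,v)$ we have $F(\zeta+(x,v))=F(\zeta)$.
\end{lemma}

\begin{proof}
Let $O$ be a component of $\R^d\setminus K$, and let $F_O(\zeta,v)$ be the constant given by Lemma~\ref{lemma:move}. For $\epsilon>0$, choose a bounded function $F'$ with $\|F-F'\|\leq\epsilon$ which depends only on the velocities of the bodies and on the particles within some distance $R$ of them.

Since $K$ is convex and compact, $O$ contains a ball $B$ of unit volume at distance greater than $R$ from $K$. For $x\in B$ we have $F'(\zeta+(x,v))=F'(\zeta)$. Let $N_B$ be the number of particles of the first gas in $B$. By the Mecke formula,
$$
\begin{aligned}
\E\int|F_O(\zeta,v)-F(\zeta)|\,\gamma(dv)
&\leq\E\int_B\int\big|(F-F')(\zeta+(x,v))\big|\,\gamma(dv)\,dx+\epsilon\\
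&=\varrho^{-1}\,\E\big(N_B\,|F-F'|\big)+\epsilon\\
&\leq\big(\varrho^{-1}(\varrho+\varrho^2)^{1/2}+1\big)\,\epsilon\,.
\end{aligned}
$$
As $\epsilon$ is arbitrary, $F_O(\zeta,v)=F(\zeta)$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to prove that $F$ is constant. By iterating Lemma~\ref{lemma:remove}, we see that $F$ is almost surely unchanged by the addition of finitely many particles. For any $R$, there is a positive probability that no particle lies within distance $R$ of the bodies, and every state is obtained from such a state by adding finitely many particles. Thus $F$ does not depend on the particles within distance $R$. By Kolmogorov's zero-one law, $F=F(V_1,V_2)$ is a function of the velocities of the two bodies alone.

Let $\mathbf n$ be the outer normal of a facet of $K$. Given $V_1$, $V_2$ and a velocity $v$ with $\langle v-V_1,\mathbf n\rangle<0$, there is a set of positions of positive measure from which a particle of velocity $v$ hits this facet of the first body before time $1$. With positive probability, no other collision occurs in either gas up to that time. By \eqref{eq:collision}, the Mecke formula and the invariance of $F$, we conclude that
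$$
F(V_1-a\mathbf n,V_2)=F(V_1,V_2)\quad\text{for almost all }(V_1,V_2)\text{ and }a>0\,.
$$
So $F$ is invariant under translations of $V_1$ along $\mathbf n$. The normals of the facets span $\R^d$, hence $F$ does not depend on $V_1$. By symmetry it does not depend on $V_2$.
\end{proof}

\section{Random mirrors}
\label{sec:mirrors}

Consider a stationary mirror system, and attach to its mirrors independent labels, uniformly distributed in $[0,1]$. Let $M$ be the space of pairs formed by a labelled configuration, for which the origin is not a corner, and a frame $\mathsf F\in O(2)$. The measure $\mu$ is the product of the law of the configuration and of the Haar measure.

If the origin lies on a mirror, we also record a side of the mirror, and we identify $\mathsf F$ with its reflection in the mirror. For small $z$, the map $T_z$ moves the origin to $\mathsf Fz$. On a mirror we use the representative for which $\mathsf Fz$ points to the recorded side. The circle acts by composing $\mathsf F$ on the right with rotations. As in subsection~\ref{ssec: doubled}, these charts partition $M$ into translation surfaces and define a function $r$ for which (L1) and (L3) hold.

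\begin{lemma}
The space $M$ is a flat lamination.
\end{lemma}

\begin{proof}
A compact disc without corners meets the mirrors in finitely many disjoint chords. Therefore $r$ is at least the minimum of $1$ and of the distance from the origin to the nearest corner. Since the corners have finite density, (L4) follows.

For a fixed configuration, $T_z$ is a billiard map on a subset of $\R^2\times O(2)$. It is injective, it preserves the product of the Lebesgue and Haar measures, and it moves base points by at most $|z|$. Let $A\subset\{r>|z|\}$. By stationarity, the expected measures of the sets of frames over the square $[0,L]^2$ whose states lie in $A$ and in $T_zA$ are $L^2\mu(A)$ and $L^2\mu(T_zA)$. They differ by $O(L)$, which proves (L2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirrors}]
The flow $\phi^X_\R$ follows the light ray with initial direction $\mathsf F(1,0)$, which is uniformly distributed. Let $D\in(0,\infty]$ be the diameter of the forward ray in the plane. Let $\kappa$ be the infimum of the labels of the mirrors which it meets, with $\kappa=1$ if it meets none.

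Along the flow, $D$ is non-increasing and $\kappa$ is non-decreasing. As $\mu$ is an invariant probability measure, both are almost everywhere invariant. By Theorem~\ref{thm:parallel}, applied to $\arctan D$ and to $\kappa$, they are also invariant under $\phi^Y_\R$. So, for almost every $\omega$, they are unchanged by all finite compositions of the maps $\phi^X_s$ and $\phi^Y_s$ with $s$ rational. Among these compositions are the motions along staircase paths which avoid the mirrors and have rational steps parallel to the axes of $\mathsf F$. The endpoints of these paths are dense in the vacant component.

Suppose that $D(\omega)<\infty$. Then the ray meets at least one mirror, and only finitely many, so $\kappa(\omega)$ is the label of a unique mirror $I$. The ray issued from the endpoint of any of the above paths has the same diameter and the same least label. It therefore meets $I$. A dense subset of the vacant component thus lies within distance $D(\omega)$ of $I$, and the vacant component is bounded. The theorem now follows from Fubini's theorem.
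\end{proof}

\end{document}
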